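\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\SL}{\operatorname{SL}}

\title[Singular vectors on affine subspaces]{The Hausdorff dimension of singular vectors on affine subspaces of small codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the singular vectors on a $d$-dimensional affine subspace of $\R^n$ have Hausdorff dimension exactly $d-\frac{n}{n+1}$ whenever the parameter of the subspace has Diophantine exponent at most $1/20$. This covers every subspace of codimension at most $(n+1)/21$ that is not very well approximable. For hyperplanes, and for subspaces with rational direction, the exponent may be of order $n$. The formula fails for some subspaces of exponent $1$, on which the upper bound of Shah and Yang is attained.
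\end{abstract}

\maketitle

\section{Introduction}

Following Khintchine \cite{Khi}, we call $x\in\R^n$ \emph{singular} if, given any $\eps>0$, the inequalities
\[
|q\cdot x-p|\le\eps Q^{-n},\qquad 0<\|q\|\le Q
\]
can be solved in integers as soon as $Q$ is large. For $n\ge2$ these vectors form a set of Hausdorff codimension $\frac n{n+1}$, by theorems of Cheung \cite{Che} and Cheung and Chevallier \cite{CC}. Kadyrov, Kleinbock, Lindenstrauss and Margulis \cite{KKLM} and Das, Fishman, Simmons and Urba\'nski \cite{DFSU} extended this to matrices. Much less is known on submanifolds. Kleinbock, Moshchevitin and Weiss \cite{KMW} found totally irrational singular vectors on analytic manifolds of dimension at least two. Bugeaud, Cheung and Chevallier \cite[Problem 4]{BCC} asked for the dimension on the Veronese curve. For affine subspaces, Shah and Yang \cite{SY1} proved an upper bound. Marstrand's slicing theorem suggests that the codimension inside a subspace should still be $\frac n{n+1}$, but it says nothing about any given subspace.

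We prove this formula under explicit Diophantine conditions, for subspaces whose codimension is at most a fixed proportion of $n$.

Throughout, $2\le d<n$, $m=n-d$ and $N=n+1$. Put $\tilde s=(1,s)$ for a row vector $s\in\R^d$. A real $(d+1)\times m$ matrix $A$ parametrizes the subspace $\{(s,\tilde sA):s\in\R^d\}$. Its exponent $\omega(A)$ is the supremum of those $\omega$ for which $\|p+Aq\|\le\|q\|^{-\omega}$ has infinitely many solutions $(p,q)\in\Z^{d+1}\times(\Z^m\setminus\{0\})$. Let $\Sing_A$ be the set of $s$ for which $(s,\tilde sA)$ is singular.

\begin{thm}\label{thm:main}
We have
\[
\dim_H\Sing_A=d-\frac n{n+1}
\]
in each of the following cases:
\begin{enumerate}
\item[(a)] $\omega(A)\le1/20$;
\item[(b)] $\omega(A)\le\omega_0<1$ and $m\le\mu_0N$, where $\mu_0>0$ depends only on $\omega_0$;
\item[(c)] the last $d$ rows of $A$ are rational, $m\le N/21$ and $\omega(A)\le n/20$;
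\item[(d)] $m=1$, $n>60$ and $\omega(A)\le n/50$.
\end{enumerate}
\end{thm}

\begin{remark}
One always has $\omega(A)\ge\frac m{d+1}$, and $A$ is \emph{not very well approximable} when equality holds. Case (a) includes all such $A$ with $m\le N/21$. For these, \cite[Theorem 1.1]{SY1} gives the bound $d-\frac d{d+1}$. If $m$ is fixed, $\omega(A)=1/20$ and $n\to\infty$, that theorem gives $d-o(1)$, while the true value is $d-1+o(1)$. Case (c) concerns, for instance, vectors with $m$ prescribed coordinates. By Schmidt's subspace theorem, these may be any real algebraic numbers which together with $1$ are linearly independent over $\mathbb Q$.
\end{remark}

The lower bound needs no hypothesis. The upper bound does: the constant $1/20$ cannot be raised to $1$, as the case $\beta=\sqrt2$ of the next theorem shows.

\begin{thm}\label{thm:lower}
\begin{enumerate}
\item For every $A$ we have $\dim_H\Sing_A\ge d-\frac n{n+1}$.
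\item Let $\beta$ be a real algebraic integer of degree $r\ge2$, let $N=r(d+1)$, and let $A=(\beta I_{d+1},\dots,\beta^{r-1}I_{d+1})$. Then $\omega(A)=r-1=\frac m{d+1}$ and $\dim_H\Sing_A=d-\frac d{d+1}$.
\end{enumerate}
\end{thm}

So the bound of Shah and Yang is attained whenever $d+1$ divides $n+1$. Subspaces over number fields are a known obstruction to equidistribution; see \cite{SY2}. We do not determine the dimension for general subspaces of large codimension.

\medskip

We work on the space $X=\SL_N(\R)/\SL_N(\Z)$ of unimodular lattices, with
\[
g_t=\begin{pmatrix}e^{nt/N}&\\&e^{-t/N}I_n\end{pmatrix},\qquad
u(x)=\begin{pmatrix}1&x\\&I_n\end{pmatrix},\qquad
u_A=\begin{pmatrix}I_{d+1}&A\\&I_m\end{pmatrix}.
\]
Write $y_A=u_A\Z^N$, and $u(s)=u((s,0))$ for $s\in\R^d$. The matrices $u((s,\tilde sA))$ and $u(s)u_A$ differ on the left by a fixed element commuting with $g_t$. Hence Dani's correspondence \cite{Dan} says that $s\in\Sing_A$ exactly when $g_tu(s)y_A$ diverges. Let $E_A\supset\Sing_A$ be the set of $s$ for which this trajectory \emph{diverges on average}, that is, visits each compact set at a set of times of density zero. Theorem \ref{thm:main} is a consequence of Theorem \ref{thm:lower}(1) and the following.

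\begin{thm}\label{thm:upper}
In each of the cases {\rm(a)--(d)}, $\dim_HE_A\le d-\frac n{n+1}$.
\end{thm}

The proof in \cite{SY1} builds a height function adapted to the subspace. We keep the height function of \cite{KKLM}, and show that the subspace inherits its contraction rate from the whole horosphere (Theorem \ref{thm:inherit}). Small pieces of the subspace, once renormalized by the flow, become $d$-planes in a common unstable leaf. A lattice point count shows that few of these planes lie near any one hyperplane. An $L^2$ estimate then compares the average over the planes with the average over their neighborhoods.

That estimate is of the kind used by Falconer \cite{Fal} for exceptional projections and by Tsujii \cite{Tsu} for solenoidal attractors. Passing from high dimension to equidistribution by Cauchy--Schwarz is also familiar from work such as \cite{LMW}. The conclusion is analogous to the slicing theorems of Shmerkin \cite{Shm} and Wu \cite{Wu}, which we do not use. The lower bound is a quantitative form of Khintchine's construction by successive rational hyperplanes \cite{Khi,KMW}.

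\section{Margulis function}

Norms are Euclidean unless stated otherwise. Implied constants may depend on $n$, $A$ and other fixed data, but not on the time, the lattice, or the truncation level $M$ below.

For $v=(p,q)\in\R^{d+1}\times\R^m$ put $f_v=p+Aq$. We regard $v$ as the affine function $v(s)=\tilde sf_v$, whose gradient $\nabla v$ consists of the last $d$ coordinates of $f_v$. Then
\begin{equation}\label{eq:coord}
g_tu(s)u_Av=e^{-t/N}\bigl(e^tv(s),\nabla v,q\bigr).
\end{equation}

Let $R(\Lambda)$ be the covering radius of a lattice $\Lambda\subset\R^N$. In terms of successive minima, $R(\Lambda)\asymp\lambda_N(\Lambda)\asymp\lambda_1(\Lambda^*)^{-1}$. Our height function on $X$ is $\alpha=R^n$. It is proper, $\alpha\gg1$, and $\alpha(hy)\le\|h\|^n\alpha(y)$.

Given a bounded, uniformly continuous $\varphi\ge0$ on $X$, put
\[
\Phi_t(y)=\alpha(g_ty)\exp\Bigl(-\int_0^t\varphi(g_ry)\,dr\Bigr).
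\]
Let $\Phi_t^M(y)$ equal $\Phi_t(y)$ if $\alpha(g_ry)\le M$ for all $r\in[0,t]$, and $0$ otherwise. Then $\Phi_t^M\le M$ and
\begin{equation}\label{eq:cocycle}
\Phi^M_{t+t'}(y)=\Phi_t^M(y)\,\Phi^M_{t'}(g_ty)/\alpha(g_ty).
\end{equation}
We say that $\varphi$ satisfies the \emph{$\kappa$-contraction hypothesis} if
\begin{equation}\label{eq:CH}
\int_{[-1/2,1/2]^n}\Phi_t(u(x)y)\,dx\ll e^{-\kappa t}\alpha(y)\qquad(t\ge0,\ y\in X).
\end{equation}
The same bound then holds over any fixed ball of $\R^n$.

\begin{lem}\label{lem:ambient}
For every $0<\kappa<n/N$, some nonnegative $\varphi\in C_c(X)$ satisfies the $\kappa$-contraction hypothesis.
\end{lem}

\begin{proof}
Let $\alpha_i(y)$ be the reciprocal of the least covolume of a rank $i$ subgroup of $y$. We use the Margulis inequality of \cite[\S\S3--4]{KKLM}, which in our normalization reads as follows. There is $C_0=C_0(n)$ such that for every large $t$ there are a compact $K\subset X$ and a combination $\tilde\alpha$, with positive coefficients, of $1$ and the functions $\alpha_i^{n/(N-i)}$, $1\le i\le n$, satisfying
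\[
2^{-n}\int_{[-1,1]^n}\tilde\alpha(g_tu(x)y)\,dx\le C_0te^{-nt/N}\tilde\alpha(y)\qquad(y\notin K).
\]
Since $\alpha_i\asymp\lambda_{i+1}\cdots\lambda_N$, we have $\tilde\alpha\asymp\alpha$. Fix such a $t\ge\log3$ with $C_0te^{-nt/N}\le e^{-\kappa t}$. For $y\in K$ the left side is at most $De^{-\kappa t}\tilde\alpha(y)$, for some $D\ge1$.

Let $x_1,x_2,\dots$ be independent and uniform in $[-1,1]^n$. Put $y_0=y$ and $y_j=g_tu(x_j)y_{j-1}$. By induction,
\[
\mathbb E\bigl[\tilde\alpha(y_l)D^{-\#\{j<l:\,y_j\in K\}}\bigr]\le e^{-\kappa lt}\tilde\alpha(y).
\]
The sum $x=\sum_je^{-(j-1)t}x_j$ has density $2^{-n}$ on $[-\frac12,\frac12]^n$, and $g_{jt}u(x)y\in u([-2,2]^n)y_j$. Choose $\varphi\ge t^{-1}\log D$ on $\bigcup_{0\le r\le t}g_ru([-2,2]^n)K$. Then \eqref{eq:CH} holds at the times $lt$, and hence at all times.
\end{proof}

Let $P\subset\SL_N(\R)$ consist of the matrices with first row $(*,0,\dots,0)$.

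\begin{lem}\label{lem:stable}
Let $\eps>0$ and $C\ge1$. Suppose that $h\in P$ is close enough to the identity in terms of $\eps$ and $\varphi$, or that $h=u(x)$ with $\|x\|\le Ce^{-t}$. Then $\Phi_t^M(hy)\ll e^{\eps t}\Phi_t^{C'M}(y)$ for a constant $C'$.
\end{lem}

\begin{proof}
The conjugates $g_rhg_{-r}$, $0\le r\le t$, are bounded. Outside an interval of $r$ of bounded length, they are so close to the identity that they change $\varphi$ by at most $\eps$.
\end{proof}

\section{Diophantine exponents and non-concentration}

Let $\pi:\R^N\to\R^{d+1}$ be the projection to the first $d+1$ coordinates. For a bounded set $S\subset\R^d$, let $S(C,t)$ be its $Ce^{-t/2}$-neighborhood.

We call $S$ \emph{regular} if there is $a\in[1,n]$ with the following property. Let $C\ge1$, let $\tau$ be large, and put
\[
\rho=N\tau,\qquad W=a\tau .
\]
Given $y\in X$ and a unit vector $Y\in\R^N$, let $\cB$ be the set of $s\in S(C,\rho)$ for which some $h\in\SL_N(\R)$ satisfies
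\begin{equation}\label{eq:B}
\|h\|\le C,\qquad g_\rho u(s)y_A=hy,\qquad\|\pi(hY)\|\le Ce^{-W}.
\end{equation}
Then the Lebesgue measure of $\cB$ satisfies, uniformly in $y$ and $Y$,
\begin{equation}\label{eq:regular}
|\cB|\ll_C\tau^Ne^{-\rho-(m+1)W}.
\end{equation}

\begin{prop}\label{prop:regular}
In cases {\rm(a)--(c)} every ball is regular. In case {\rm(d)}, $\R^d$ is the union of countably many regular sets and a set of Hausdorff dimension at most $d-1$.
\end{prop}

We first put the hypotheses in the form that will be used.

\begin{lem}\label{lem:param}
In cases {\rm(a)--(c)} there are $\nu,\theta\in(0,1)$, $a\in[1,n]$ and $b>0$ with
\begin{equation}\label{eq:param}
\theta<1-\nu-\frac{1+\nu a}b,\qquad m+\theta N\le N-b,\qquad\frac{(N-b)\theta a}{1+\nu a}\ge N+(2m+1)a,
\end{equation}
such that the following holds for $b'\in\{0,b\}$. If $v=(p,q)\in\Z^N\setminus\{0\}$, $s\in\R^d$, $\tau\ge0$ and
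\[
\|f_v\|\le Qe^{-b'\tau},\qquad\|q\|\le Qe^{a\tau},\qquad|v(s)|\le Qe^{-N\tau},
\]
then $Q\gg e^{((1-\nu)b'-\nu a)\tau}$.
\end{lem}

\begin{proof}
In cases (a) and (c) we have $N\ge21m\ge21$, and \eqref{eq:param} holds for $\nu=\frac1{20}$, $a=10$, $b=5$, $\theta=\frac35$. In case (b) take $\theta=\frac12$ and $\nu<\frac12$ with $\frac\nu{1-\nu}>\omega_0$. Next choose $a$ with $a>2(1+\nu a)$, then $b$ large, and finally $\mu_0$ small. This gives \eqref{eq:param} and $a\le n$, since $1/N\le m/N\le\mu_0$.

The bound on $Q$ is clear if $\|f_v\|\gg1$, so assume $q\ne0$. In cases (a) and (b) it follows from $\|f_v\|\gg\|q\|^{-\nu/(1-\nu)}$. In case (c), $\nabla v\ne0$ implies $\|f_v\|\gg1$. If $\nabla v=0$, then $|v(s)|=\|f_v\|\gg\|q\|^{-N/20}$. This gives $Q\gg e^{10N\tau/(N+20)}\ge e^{5\tau}$, which is enough.
\end{proof}

\begin{remark}
For large $n$, the choice $\nu=\frac17$, $a=5$, $b=250$, $\theta=0.85$ allows (a) to be weakened to $\omega(A)<1/6$.
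\end{remark}

The rest of this section proves Proposition \ref{prop:regular}. In case (d) we take $a=40$ and $b=1$. We may assume that $\cB$ is not empty.

\subsection{Vectors adapted to $Y$}
The convex body $\{z+cY:\|z\|\le1,\ |c|\le e^W\}$ has volume $\asymp e^W$. Let $e^{-\chi_1\tau}\le\dots\le e^{-\chi_N\tau}$ be the successive minima of $y$ for this body, attained at independent vectors $w_k\in y$. Put
\[
H_k=e^{(1-\chi_k)\tau},\qquad\bar\chi_k=\min\{1,\max\{0,\chi_k\}\}.
\]
Minkowski's second theorem gives
\begin{equation}\label{eq:sum}
\chi_1+\dots+\chi_N=a+O(1/\tau).
\end{equation}
Write $e^\tau w_k=c_kY+O(H_k)$ with $|c_k|\le H_ke^W$. These data depend only on $y$, $Y$ and $\tau$.

For $s\in\cB$ take $h$ as in \eqref{eq:B}, and let $\zeta\in\R^m$ consist of the last $m$ coordinates of $hY$. Define independent vectors $v_k=(p_k,q_k)\in\Z^N$ by $g_\rho u(s)u_Av_k=hw_k$, and put $f_k=f_{v_k}$. By \eqref{eq:coord},
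\begin{equation}\label{eq:boxes}
|v_k(s)|\ll H_ke^{-\rho},\qquad\|f_k\|\ll H_k,\qquad q_k=c_k\zeta+O(H_k).
\end{equation}
In particular $\|q_k\|\ll H_ke^W$.

Go through $k=1,\dots,N$ in order. Let $\delta_k$ be the distance from $f_k$ to the span of the previously selected $f_j$, and \emph{select} $k$ if $\delta_k\ge e^{-b\tau}H_k$.

\subsection{Counting}

\begin{lem}\label{lem:count}
Suppose that for each $s\in\cB$ the selected indices have an initial segment $I$ with $\chi_k>0$ for $k\in I$, with $m+|I|-1\le N-b$, and with $\sum_{k\in I}\bar\chi_k\ge\Sigma$. Then
\[
|\cB|\ll\tau^Ne^{mW-(N-b)\Sigma\tau}.
\]
\end{lem}

\begin{proof}
Fix $I$, a cube of side $e^{-W}$ containing $\zeta$, and the dyadic size of each $\delta_k$, $k\in I$. There are $O(\tau^Ne^{mW})$ choices. Each $q_k$ now lies in a fixed cube of side $O(H_k)$.

Once $(v_k)_{k\in I}$ is given, the first inequality of \eqref{eq:boxes} confines $s$ to a set of measure
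\[
\ll\prod_{k\in I}H_ke^{-\rho}/\delta_k .
\]
Indeed, the points $z=r\tilde s$, $1\le r\le2$, lie in a bounded part of $\R^{d+1}$ and satisfy $|zf_k|\ll H_ke^{-\rho}$, while $\|\bigwedge_{k\in I}f_k\|=\prod_{k\in I}\delta_k$.

We count the $v_k$ in order. Suppose $k$ has $i$ predecessors in $I$, so that $i\le d$ and $m+i\le N-b$. Put $\bar H=\max\{1,H_k\}=e^{(1-\bar\chi_k)\tau}$. There are $O(\bar H^m)$ choices of $q_k$. For each of them, $f_k$ lies in a translate of $\Z^{d+1}$, within $O(H_k)$ of the origin and within $O(\delta_k)$ of a known $i$-dimensional subspace. This leaves $O(\bar H^i\max\{1,\delta_k\}^{d+1-i})$ choices. So the index $k$ contributes the factor
\[
\bar H^{m+i}\max\{1,\delta_k\}^{d+1-i}H_ke^{-\rho}/\delta_k .
\]
If $\delta_k\ge1$, this is $\ll\bar H^Ne^{-\rho}$, because $\delta_k\ll H_k$. If $\delta_k<1$, it is $\ll\bar H^{N-b}e^{b\tau-\rho}$. Both are at most $e^{-(N-b)\bar\chi_k\tau}$.
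\end{proof}

\subsection{Cases (a)--(c)}
Lemma \ref{lem:param} with $b'=0$ and \eqref{eq:boxes} give $H_k\gg e^{-\nu a\tau}$, that is, $\chi_k\le1+\nu a+O(1/\tau)$. By \eqref{eq:sum},
\begin{equation}\label{eq:barsum}
\sum_k\bar\chi_k\ge\frac a{1+\nu a}-O(1/\tau).
\end{equation}

We claim that if $\chi_j>0$, then the number $i$ of selected indices in $[1,j]$ is at least $\theta j$. Let $\Pi$ be the orthogonal projection onto the span of the corresponding $f_k$. Consider the symmetric convex set of $z\in\R^j$ with
\[
|z_k|\le Q/H_k\quad(k\le j),\qquad\Bigl\|\sum_kz_k\Pi f_k\Bigr\|\le Qe^{-b\tau}.
\]
In the variables $z_kH_k/Q\in[-1,1]$, the second condition bounds by $e^{-b\tau}$ a linear map of norm $O(1)$ and rank at most $i$. As $H_k\le e^\tau$, the set has volume $\gg e^{-ib\tau}(Qe^{-\tau})^j$. By Minkowski's theorem it contains a nonzero integer point $z$ for some $Q\asymp e^{(1+ib/j)\tau}$.

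Since $\|f_k-\Pi f_k\|\le e^{-b\tau}H_k$ for $k\le j$, the nonzero integer vector $v=\sum z_kv_k=(p,q)$ satisfies
\[
\|f_v\|\ll Qe^{-b\tau},\qquad\|q\|\ll Qe^W,\qquad|v(s)|\ll Qe^{-\rho}.
\]
Lemma \ref{lem:param} with $b'=b$ gives $1+ib/j\ge(1-\nu)b-\nu a-O(1/\tau)$. The claim follows from the first inequality of \eqref{eq:param}.

Let $I$ consist of the first $\lceil\theta N\rceil$ selected indices with $\chi_k>0$, or all of them if there are fewer. Then $|I\cap[1,j]|\ge\theta j$ whenever $\chi_j>0$. The $\bar\chi_k$ are nonincreasing, so partial summation gives $\sum_{k\in I}\bar\chi_k\ge\theta\sum_k\bar\chi_k$. Now \eqref{eq:regular} follows from Lemma \ref{lem:count}, \eqref{eq:barsum} and \eqref{eq:param}.

\subsection{Case (d)}
We begin by defining the exceptional set. For an integer $l\ge1$, give $\R^N$ the norm $\|v\|_*=\|(f_v,e^{-40l}q)\|$. For a rational subspace $V$ let $D(V)$ be the covolume of $V\cap\Z^N$ in this norm, with $D(0)=1$. Since $m=1$, only one direction has been contracted. Hence $D(V)$ is $\gg e^{-40l}$ times the Euclidean covolume, and in particular $D(V)\gg e^{-40l}$.

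Fix a rational subspace $V_l$ minimizing $D(V)e^{8l\dim V}$. If $V_l\ne0$, then $D(V_l)\le1$, so we can fix a nonzero $v^{(l)}\in V_l\cap\Z^N$ with $\|v^{(l)}\|\ll e^{40l}$. In that case put
\[
L_l=\{s:|v^{(l)}(s)|\le e^{-l}\|f_{v^{(l)}}\|\}.
\]
Otherwise put $L_l=\emptyset$. Inside a given ball, $L_l$ is covered by $O(e^{(d-1)l})$ balls of radius $e^{-l}$. Thus $\limsup_lL_l$ has dimension at most $d-1$. It remains to show that $S=B\setminus\bigcup_{l\ge l_0}L_l$ is regular for every ball $B$ and every $l_0$.

\subsubsection*{Case 1: $\sum_{k\ge5}\chi_k\ge3$}
Then $\sum_{k\ge3}\bar\chi_k\ge3$, whether or not $\chi_5\ge1$. By \eqref{eq:sum} and \eqref{eq:boxes}, the $N$ vectors
\[
H_k^{-1}\bigl(e^\rho v_k(s),\nabla v_k,e^{-W}q_k\bigr)
\]
are bounded and have determinant $\gg1$ in absolute value. So their combinations with unit coefficient vector $z$ have norm $\gg1$. If three indices were not selected, then $\|\sum z_kf_k/H_k\|\ll e^{-\tau}\|z\|$ on a three-dimensional space of vectors $z$. Some unit $z$ in that space also annihilates the first and last coordinates above, which is a contradiction.

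Thus Lemma \ref{lem:count} applies with $\Sigma=3$, where $I$ consists of all selected indices with $\chi_k>0$. This gives \eqref{eq:regular}, since $3(N-1)\ge N+120$.

\subsubsection*{Case 2: $\sum_{k\ge5}\chi_k<3$}
We show that this contradicts $\cB\neq\emptyset$. Let $s\in\cB$ and $l=\lfloor\tau\rfloor$, and let $V$ be the span of $v_1,\dots,v_4$. By \eqref{eq:sum},
\[
D(V)\ll H_1H_2H_3H_4\ll e^{-33\tau},
\]
so $V_l\ne0$. If $V_l\not\subset V$, then minimality and the submodularity of covolumes give
\[
D(V+V_l)\le D(V)\frac{D(V_l)}{D(V\cap V_l)}\ll e^{-41\tau},
\]
which is impossible. Hence $v=v^{(l)}$ is a real combination $\sum_{k\le4}z_kv_k$. Cramer's rule gives
\[
|z_k|H_k\ll\|v\|_*H_1H_2H_3H_4/D(V)\ll e^{7\tau}(1+\|f_v\|).
\]
As $\omega(A)<N/50$, we have $\|f_v\|\gg e^{-4N\tau/5}$. Therefore $|v(s)|\ll e^{(7-N/5)\tau}\|f_v\|\le e^{-5\tau}\|f_v\|$. This puts the $Ce^{-\rho/2}$-ball around $s$ inside $L_l$, although that ball meets $S$. \qed

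\section{Contraction hypothesis on the subspace}

\begin{thm}\label{thm:inherit}
Let $\varphi$ satisfy the $\kappa$-contraction hypothesis with $0\le\kappa\le1$, and let $S$ be regular. Then for all $C\ge1$ and $\eps>0$,
\[
Z_C(T,M):=\int_{S(C,T)}\Phi_T^M(u(s)y_A)\,ds\ll Me^{-(\kappa-\eps)T}\qquad(T\ge0,\ M\ge1).
\]
\end{thm}

\subsection{Averages over a family of planes}

\begin{lem}\label{lem:fourier}
Let $A_i$ be finitely many $(d+1)\times m$ matrices, with weights $w_i\ge0$. Let $F\ge0$ be bounded, measurable and compactly supported on $\R^d\times\R^m$, and let $1\le Q_0\le Q_1\le Q_2$. Put
\begin{align*}
\mathcal I(Q)&=\sum_iw_iQ^m\int_{\|\sigma\|\le2}\int_{\|z-\tilde\sigma A_i\|\le1/Q}F(\sigma,z)\,dz\,d\sigma,\\
\mathcal E&=\sum_{i,j}w_iw_j\bigl|\{\xi\in\R^m:Q_1/2\le\|\xi\|\le Q_2,\ \|(A_i-A_j)\xi\|\le1\}\bigr|.
\end{align*}
Then for every $J\ge1$,
\[
\mathcal I(Q_2)\ll_{n,J}(Q_1/Q_0)^m\mathcal I(Q_0)+(Q_0/Q_1)^J\|F\|_\infty\sum_iw_i+\|F\|_2\,\mathcal E^{1/2}.
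\]
\end{lem}

\begin{proof}
Choose a Schwartz function $\psi\ge0$ on $\R^m$, at least $1$ on the unit ball, with $\hat\psi$ supported in the unit ball. In $\mathcal I(Q_2)$ we majorize the kernel by $Q_2^m\psi(Q_2(z-\tilde\sigma A_i))$. Split
\[
Q_2^m\psi(Q_2\,\cdot)=K_0+K_1,\qquad\hat K_0(\xi)=\hat\psi(\xi/Q_2)\,\psi_0(\xi/Q_1),
\]
where $\psi_0$ is smooth, compactly supported, and equal to $1$ on the unit ball. Then $|K_0(z)|\ll Q_1^m(1+Q_1\|z\|)^{-m-J}$. The regions $\|z\|\le1/Q_0$ and $\|z\|>1/Q_0$ give the first two terms.

The function $\hat K_1$ is bounded and supported in $Q_1\le\|\xi\|\le Q_2$. By Cauchy--Schwarz, and Plancherel in $z$, the contribution of $K_1$ is $\ll\|F\|_2$ times the square root of
\[
\int_{Q_1\le\|\xi\|\le Q_2}\int_{\|\sigma\|\le2}\Bigl|\sum_jw_je^{2\pi i\tilde\sigma A_j\xi}\Bigr|^2d\sigma\,d\xi .
\]
Replace $\xi$ by $r\xi$, average over $r\in[1,2]$, and use the variable $x=r\tilde\sigma\in\R^{d+1}$. The integral is then
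\[
\ll\int_{Q_1/2\le\|\xi\|\le Q_2}\int_{\R^{d+1}}\Psi(x)\Bigl|\sum_jw_je^{2\pi ixA_j\xi}\Bigr|^2dx\,d\xi,
\]
where $\Psi\ge0$ is a Schwartz function, at least $1$ for $\|x\|\le5$, with $\hat\Psi$ supported in the unit ball. Expanding the square bounds this by $O(\mathcal E)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:inherit}}
Let $\lambda$ be the infimum of those $\lambda'\ge0$ for which $Z_C(T,M)\ll_CMe^{(\lambda'-\kappa)T}$ holds for every $C$. Since $\Phi_T^M\le M$, we have $\lambda\le\kappa\le1$. Suppose that $\lambda>0$.

Put $\eta=\lambda/2$, let $\eps>0$ be small, and let $a$ be the parameter of $S$. For large $T$ write
\[
T=(N+a+\eta)\tau,\quad\rho=N\tau,\quad W=a\tau,\quad W_0=W-\eps\tau,\quad W_2=W+\eta\tau.
\]
Thus $T=\rho+W_2$ and $\rho\ge T/2$.

The symbol $\lesssim$ means $\ll$ up to a factor $e^{O(\eps\tau)}$, where the constant in the exponent depends only on $n$. We write $M'$ for a constant multiple of $M$, and $Z(t)$ for $Z_{C'}(t,M')$; these constants may change from line to line. By the definition of $\lambda$,
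\begin{equation}\label{eq:known}
Z(t)\lesssim Me^{(\lambda-\kappa)t}\qquad(0\le t\le T).
\end{equation}
We shall prove that
\begin{equation}\label{eq:goal}
Z_C(T,M)\lesssim Me^{-\kappa T+\lambda(\rho+W)}=Me^{(\lambda-\kappa)T-\lambda\eta\tau}.
\end{equation}
For $\eps$ small in terms of $\lambda$ and $n$, this contradicts the definition of $\lambda$.

\subsubsection*{Renormalization}
Take a maximal $e^{-\rho}$-separated set $\{s_i\}$ in $S(C,T)$. Put
\[
y_i=g_\rho u(s_i)y_A,\qquad w_i=e^{-d\rho}\,\Phi_\rho^{M'}(u(s_i)y_A)/\alpha(y_i)\le e^{-d\rho}.
\]
We have $g_\rho u(s_i+e^{-\rho}\sigma)y_A=u(\sigma)y_i$. So \eqref{eq:cocycle} and Lemma \ref{lem:stable} give
\begin{equation}\label{eq:split}
Z_C(T,M)\lesssim\sum_iw_i\int_{\|\sigma\|\le1}\Phi^M_{W_2}(u(\sigma)y_i)\,d\sigma .
\end{equation}
The balls $B(s_i,4e^{-\rho})$ have bounded overlap and lie in $S(C+4,T)$. The same reasoning therefore gives
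\begin{equation}\label{eq:glue}
\sum_iw_i\int_{\|\sigma\|\le4}\Phi^{M'}_t(u(\sigma)y_i)\,d\sigma\lesssim Z(\rho+t)\qquad(0\le t\le W_2).
\end{equation}

By reduction theory, each $y_i$ is obtained from $\Z^N$ by a diagonal matrix with entries $e^{O(\tau)}$, followed by a bounded matrix. Hence, given a small neighborhood $\Omega$ of the identity, the indices fall into $O_\Omega(\tau^n)$ classes, in each of which $y_i=h_iy$ with $h_i\in\Omega$ and a common lattice $y$. We fix $\Omega$ in terms of $\eps$. It suffices to bound the part of \eqref{eq:split} coming from one class, and from now on all sums run over that class.

Write the top $d+1$ rows of $h_i$ as $C_i(I_{d+1},A_i)$, where $C_i$ is near the identity and $A_i$ is near $0$. Put $x_i(\sigma)=(\sigma,\tilde\sigma A_i)\in\R^n$. Comparing first rows, we find for $\|\sigma\|\le4$ that
\begin{equation}\label{eq:holonomy}
u(\sigma)h_i=h'u(x_i(\sigma')).
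\end{equation}
Here $h'\in P$ is near the identity, and $\tilde\sigma'$ is proportional to $\tilde\sigma C_i$. The map $\sigma\mapsto\sigma'$ is $C^1$-close to the identity.

Let $F(x)=\Phi^{M'}_{W_2}(u(x)y)$ for $\|x\|\le10$, and $F(x)=0$ otherwise. We apply Lemma \ref{lem:fourier} with $Q_0=e^{W_0}$, $Q_1=e^W$ and $Q_2=e^{W_2}$. By \eqref{eq:holonomy} and both cases of Lemma \ref{lem:stable}, the contribution of our class is $\lesssim\mathcal I(Q_2)$. We estimate the three resulting terms. The middle one is $\ll Me^{-T}$ when $J$ is large.

\subsubsection*{Low frequencies}
We have $(Q_1/Q_0)^m\lesssim1$. By Fubini,
\[
\mathcal I(Q_0)\ll\sum_iw_i\int_{\|\sigma\|\le3}\int_{\|x\|\le3}F\bigl(x_i(\sigma)+e^{-W_0}x\bigr)\,dx\,d\sigma .
\]
The inner integral is over a ball in $\R^n$. By \eqref{eq:cocycle}, Lemma \ref{lem:stable} and \eqref{eq:CH}, it is
\[
\lesssim e^{-\kappa(W_2-W_0)}\,\Phi^{M'}_{W_0}(u(x_i(\sigma))y).
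\]
Using \eqref{eq:holonomy} in reverse, and then \eqref{eq:glue} and \eqref{eq:known}, we obtain
\[
\mathcal I(Q_0)\lesssim e^{-\kappa(W_2-W_0)}Z(\rho+W_0)\lesssim Me^{-\kappa T+\lambda(\rho+W)}.
\]

\subsubsection*{High frequencies}
Since $F\ll M$, \eqref{eq:CH} gives $\|F\|_2^2\ll Me^{-\kappa W_2}\alpha(y)$.

Fix $i$ and $\xi$ with $\|\xi\|\ge e^W/2$, and let $Y$ be the unit vector in the direction of $(-A_i\xi,\xi)$. If $\|(A_i-A_j)\xi\|\le1$, then $\|\pi(h_jY)\|\ll e^{-W}$. So every point $s_j+e^{-\rho}\sigma$ with $\|\sigma\|<\frac12$ satisfies \eqref{eq:B}, with $h=u(\sigma)h_j$ and a suitable constant. These balls are disjoint and $w_j\le e^{-d\rho}$. By regularity, the total weight of such $j$ is $\lesssim e^{-\rho-(m+1)W}$. Integrating over $\xi$ gives
\[
\mathcal E\lesssim e^{mW_2-\rho-(m+1)W}\sum_iw_i\le e^{-T+\eta\rho}\sum_iw_i .
\]
By \eqref{eq:glue} with $t=0$, we have $\alpha(y)\sum_iw_i\lesssim Z(\rho)\lesssim Me^{(\lambda-\kappa)\rho}$. Hence
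\[
\|F\|_2^2\,\mathcal E\lesssim M^2e^{-\kappa T-T+(\lambda+\eta)\rho}\le M^2e^{-2\kappa T+2\lambda\rho}.
\]
This proves \eqref{eq:goal}, and so $\lambda=0$. \qed

\section{Upper bound of the Hausdorff dimension}

The factor $M$ in Theorem \ref{thm:inherit} does no harm if we cover at the times when the height reaches a new record.

\begin{proof}[Proof of Theorem \ref{thm:upper}]
By Proposition \ref{prop:regular} it suffices to treat $E_A\cap S$ for a regular set $S$. Fix $0<\kappa<n/N$ and $\eps>0$, and take $\varphi$ from Lemma \ref{lem:ambient}. Let $S_{T,M}$ be the set of $s\in S$ such that
\[
\Phi_T^M(u(s')y_A)\ge Me^{-\eps T}\quad\text{for all }s'\in B(s,e^{-T}).
\]
By Theorem \ref{thm:inherit}, $S_{T,M}$ is covered by $O(e^{(d-\kappa+2\eps)T})$ balls of radius $2e^{-T}$.

Let $s\in E_A\cap S$. The sequence $\alpha(g_Tu(s)y_A)$, $T=0,1,2,\dots$, is unbounded, so infinitely many of its terms exceed all earlier ones. For such a $T$ there is a power of two $M\ge1$, with $M\asymp\alpha(g_Tu(s)y_A)\ll e^{nT}$, which bounds $\alpha(g_ru(s')y_A)$ for all $0\le r\le T$ and $s'\in B(s,e^{-T})$. Since $\varphi$ has compact support and $s\in E_A$, we also have $\int_0^T\varphi(g_ru(s')y_A)\,dr=o(T)$ uniformly on that ball. Hence $s\in S_{T,M}$ once $T$ is large.

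Only $O(T)$ values of $M$ occur for each $T$. The Hausdorff--Cantelli lemma gives $\dim_H(E_A\cap S)\le d-\kappa+2\eps$. Now let $\eps\to0$ and $\kappa\to n/N$.
\end{proof}

\section{Lower bound of the Hausdorff dimension}

Let $\beta$ be a real algebraic integer of degree $r\ge1$, and let $\cO=\Z[\beta]$. For $k\in\cO$ let $\|k\|$ be the largest modulus of a conjugate. For $K\ge1$ there are $\gg K^r$ elements with $\|k\|\le K$. Taking norms shows that they are $\gg K^{1-r}$ apart in $\R$. Minkowski's second theorem then shows that every point of $[-K,K]$ is within $O(K^{1-r})$ of some $k\in\cO$ with $\|k\|\ll K$.

\begin{prop}\label{prop:lower}
Suppose that $\Z^N$ has an $\cO$-module structure with $f_{kv}=kf_v$. Then $\dim_H\Sing_A\ge d-1+r/N$.
\end{prop}

\subsection{Finding the next short vector}
Write $w=(w_0,w',w'')\in\R\times\R^d\times\R^m$. For a lattice $\Lambda\subset\R^N$ of any covolume, put
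\[
\Lambda_{t,\sigma}=\{(e^t(w_0+\sigma w'),w',w''):w\in\Lambda\}.
\]
Its dual is $\{(e^{-t}x_0,x'-x_0\sigma,x''):x\in\Lambda^*\}$. The next lemma is uniform over all lattices, however degenerate.

\begin{lem}\label{lem:link}
For every $\eps>0$ there is $C\ge1$ with the following property. Given a lattice $\Lambda$ and a unit vector $\mathbf e\in\R^d$, there are $t\ge0$, $\sigma\perp\mathbf e$ and $w\in\Lambda$ such that $\|\sigma\|\le Ce^{-t}$, $w_0+\sigma w'=0$, $R(\Lambda_{t,\sigma})\le CR(\Lambda)$, and
\[
C^{-1}R(\Lambda_{t,\sigma})\le\|w'\wedge\mathbf e\|\le\|(w',w'')\|\le\eps R(\Lambda_{t,\sigma}).
\]
\end{lem}

\begin{proof}
Suppose the assertion fails with $C=i$ for lattices $\Lambda^i$. After rotating and scaling, $\mathbf e$ is fixed and $R(\Lambda^i)=1$. Consider subsequences and times $t_i\ge0$ for which $R(\Lambda^i_{t_i,0})$ is bounded and the duals of $\Lambda^i_{t_i,0}$ converge in the Chabauty topology. These duals have first minimum $\asymp1$, so the limit $\Delta$ is discrete and nonzero. Make the choice that maximizes the rank of $\Delta$, and replace $\Lambda^i$ by $\Lambda^i_{t_i,0}$. It suffices to prove the assertion for these lattices with $C$ independent of $i$.

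We claim that the span $U$ of $\Delta$ contains $(1,0,0)$. If not, there is $\delta>0$ with $\|(x',x'')\|\ge2\delta$ on $\Delta\setminus\{0\}$. Let $\tau_i$ be the first time at which some nonzero $x\in(\Lambda^i)^*$ has
\[
\max\{e^{-\tau_i}|x_0|,\|(x',x'')\|\}\le\delta.
\]
Then $\tau_i\to\infty$, and $e^{-\tau_i}|x_0|=\delta$ for this $x$. Also $R(\Lambda^i_{\tau_i,0})$ is bounded. A limit of the duals at the times $\tau_i$ contains $\{(0,x',x''):x\in\Delta\}$, which has the rank of $\Delta$. It also contains a vector with nonzero first coordinate. This contradicts maximality and proves the claim.

Duality is continuous in the Chabauty topology \cite{Cor}. So $\Lambda^i$ converges to $\Delta^*=\{w:w\cdot\Delta\subset\Z\}$, which spans $\R^N$ and contains $U^\perp$. If some $w\in U^\perp$ has $w'\wedge\mathbf e\ne0$, take this $w$ and $\sigma=0$. Otherwise $(1,\sigma,0)\in U$ for every $\sigma\perp\mathbf e$. In that case take any $w\in\Delta^*$ with $w'\wedge\mathbf e\ne0$, which exists since $d\ge2$, and take $\sigma\perp\mathbf e$ with $w_0+\sigma w'=0$.

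In both cases $w_0+\sigma w'=0$ and $(1,\sigma,0)\in U$. Choose $w_i\in\Lambda^i$ tending to $w$, and $\sigma_i\perp\mathbf e$ tending to $\sigma$, with $w_{i,0}+\sigma_iw_i'=0$. By Dirichlet's theorem, $\Delta$ has nonzero points arbitrarily close to the line $\R(1,\sigma,0)$. So by fixing $t$ large, we can make the first minimum of the dual of $\Lambda^i_{t,\sigma_i}$ as small as we wish for all large $i$. This gives $\|w_i\|\le\eps R(\Lambda^i_{t,\sigma_i})$. With $t$ fixed, the other inequalities hold for a constant independent of $i$.
\end{proof}

\subsection{Construction of a Cantor set}
Put
\[
|v|=\|(\nabla v,q)\|,\qquad\|v\|_{t,s}=\|(e^tv(s),\nabla v,q)\|,
\]
and let $R(t,s)$ be the covering radius of $\Z^N$ for the latter norm. Then $R(t,s)\gg e^{t/N}$, and $1\le R(t',s)/R(t,s)\le e^{t'-t}$ for $t'\ge t$. Moving $s$ to $s'$ changes the norm by a factor at most $1+e^t\|s-s'\|$. By \eqref{eq:coord}, $s\in\Sing_A$ provided
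\begin{equation}\label{eq:criterion}
\min_{v\in\Z^N\setminus\{0\}}\|v\|_{t,s}/R(t,s)\to0\qquad(t\to\infty).
\end{equation}
If $v$ vanishes somewhere in the unit ball, then $|v|\asymp\|v\|$. So there is $C_*\ge2$ with $|kv|\le(C_*-1)\|k\|\,|v|$ for all such $v\in\Z^N$ and all $k\in\cO$.

Let $\eps_j\le1$ tend to zero so slowly that the constants $C_j$ of Lemma \ref{lem:link}, taken nondecreasing, are $j^{o(1)}$. The symbols $\ll_j$ and $\asymp_j$ allow a constant times a fixed power of $C_j$. We take $j\ge j_0$ with $j_0$ large.

A \emph{cell} of level $j$ is a closed ball $B(s,e^{-t})$ together with a vector $v\in\Z^N$ such that
\begin{equation}\label{eq:cell}
v(s)=0,\qquad|v|\le C_*C_j\|\nabla v\|,\qquad R(t,s)\le j^{1/2}|v|.
\end{equation}
At level $j_0$ we take the unit ball, with $v$ the first coordinate function. We now construct the children of a cell. Put $\mathbf e=\nabla v/\|\nabla v\|$.

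\subsubsection*{Blocks}
For each $z$ in the disc $B(s,e^{-t}/2)\cap\{v=0\}$, choose $t_z$ with $R(t_z,z)=j|v|$. By \eqref{eq:cell}, $e^{-t_z}\le2j^{-1/2}e^{-t}$. Lemma \ref{lem:link}, applied to $e^{t_z/N}g_{t_z}u(z)y_A$, gives $t'\ge t_z$, $s'\in B(z,C_je^{-t'})$ and $w\in\Z^N$ with $v(s')=w(s')=0$ and
\begin{equation}\label{eq:block}
|w|\le\eps_jR(t',s'),\qquad|w|\le C_j\|\nabla w\wedge\mathbf e\|,\qquad|w|\asymp_jR(t',s')\asymp_jj|v|.
\end{equation}
The open balls $B(s',2C_je^{-t'})$ cover the disc and lie in the cell. By Vitali's lemma, a finite disjoint subfamily satisfies
\begin{equation}\label{eq:vitali}
\sum e^{-(d-1)t'}\gg_je^{-(d-1)t}.
\end{equation}
We call the corresponding balls $B(s',e^{-t'})$ the \emph{blocks} of the cell.

\subsubsection*{Children}
Write the points of a block as $s'+e^{-t'}(c\mathbf e+\sigma)$ with $\sigma\perp\mathbf e$. There are $\gg_jj^r$ elements $k\in\cO$ with $\|k\|\le|w|/|v|$, and they are $\gg_jj^{1-r}$ apart. The function $w+kv$ vanishes where
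\[
\sigma\cdot\nabla w=-c\,(\mathbf e\cdot\nabla w+k\|\nabla v\|).
\]
Restrict to $\frac1{16C_j}\le c\le\frac1{8C_j}$ and $\|\sigma\|\le\frac12$. By \eqref{eq:cell} and \eqref{eq:block}, each $k$ gives a piece of a hyperplane of area $\gg_je^{-(d-1)t'}$, and distinct pieces are $\gg_jj^{-r}e^{-t'}$ apart.

Put $t''=t'+r\log j$. A maximal $4e^{-t''}$-separated subset of the union of the pieces has $\gg_jj^{rd}$ points. Each such point $s''$ gives a child: the ball $B(s'',e^{-t''})$, with the vector $\bar v=w+kv$ that vanishes at $s''$. The doubled ball lies in the block.

We check \eqref{eq:cell} for the child. We have $|\bar v|\le C_*|w|$ and $\nabla\bar v\wedge\mathbf e=\nabla w\wedge\mathbf e$. This gives the second condition, and also $|\bar v|\asymp_jj|v|$. For the third, any point of $\R^N$ is congruent modulo $\Z^N$ to some $\zeta$ with $\|\zeta\|_{t',s''}\ll_jj|v|$. Since $e^{t'}v(s'')\asymp_j|v|$, the ratio $\zeta(s'')/v(s'')$ has modulus $\ll_jj$. It is therefore within $O(j^{1-r})$ of some $k'\in\cO$ with $\|k'\|\ll_jj$. Then $\|\zeta-k'v\|_{t'',s''}\ll_jj|v|$. Hence $R(t'',s'')\ll_j|\bar v|$, which suffices because $C_j=j^{o(1)}$.

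\subsection{Proof of Proposition \ref{prop:lower}}
Let $\mathcal K$ be the set of points lying in a cell of every level. Take $z\in\mathcal K$, and let $e^{-t_j'}$ be the radius of its block at level $j$. Then $z$ is within $e^{-t'_{j+1}}$ of the zero set of the vector $\bar v$ of its level $j+1$ cell. So for $t_j'\le t\le t'_{j+1}$, \eqref{eq:block} gives
\[
\|\bar v\|_{t,z}\le2|\bar v|\ll\eps_jR(t_j',z)\le\eps_jR(t,z).
\]
Thus $\mathcal K\subset\Sing_A$ by \eqref{eq:criterion}.

Define a probability measure $\mu$ on $\mathcal K$ as follows. The mass of a cell is divided among its blocks in proportion to $e^{-(d-1)t'}$, and the mass of a block is divided equally among its children. By \eqref{eq:vitali} and the number of children, the quantity $\mu(\text{cell})\,e^{(d-1)t}|v|^r$ grows by a factor $\ll_j1$ from a cell to a child. At level $j$ we have $|v|=(j!)^{1+o(1)}$. So the blocks of a level $j$ cell satisfy, uniformly as $j\to\infty$,
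\[
\mu(\text{block})\le|v|^{-r+o(1)}e^{-(d-1)t'}.
\]

Let $z\in\mathcal K$ and let $\delta>0$ be small. Choose the cell and child containing $z$ for which $e^{-t''}<\delta\le e^{-t}$. The ball $B(z,\delta)$ meets no other cell of that level. The block containing $z$ has radius at most $j^r\delta$. Any other block meeting $B(z,\delta)$ has radius at most $\delta$, since its double does not contain $z$. The blocks are disjoint and centered on the hyperplane $\{v=0\}$, so
\[
\mu(B(z,\delta))\le|v|^{-r+o(1)}\delta^{d-1}.
\]
Finally, $\delta^{-1/N}\le e^{t''/N}\ll R(t'',s'')\le|v|^{1+o(1)}$. Therefore $\mu(B(z,\delta))\le\delta^{d-1+r/N-o(1)}$, and the mass distribution principle applies. \qed

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Part (1) is Proposition \ref{prop:lower} with $\cO=\Z$. In part (2), the map $v\mapsto f_v$ identifies $\Z^N$ with $\Z[\beta]^{d+1}$. So the proposition gives the lower bound $d-1+\frac1{d+1}$. Taking norms shows that $\|f_v\|\gg\|v\|^{1-r}$ for $v\in\Z^N\setminus\{0\}$, whence $\omega(A)=r-1=\frac m{d+1}$. For this value of the exponent, \cite[Theorem 1.1]{SY1} states that $\dim_H\Sing_A\le\frac{d^2}{d+1}$, and the two bounds agree.
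\end{proof}

\end{document}
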